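\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\ZZ{{\mathbb{Z}}}
\def\KK{{\mathbb{K}}}
\def\cO{{\mathcal{O}}}
\def\cC{{\mathcal{C}}}
\def\cU{{\mathcal{U}}}
\def\cN{{\mathcal{N}}}
\def\cM{{\mathcal{M}}}
\def\cF{{\mathcal{F}}}
\def\cL{{\mathcal{L}}}
\def\dra{\dashrightarrow}
\def\ev{\mathrm{ev}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Birational automorphisms of cubic hypersurfaces]{Blow-up centers and birational automorphisms \\ of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

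\begin{abstract}
We show that every smooth complex cubic hypersurface of dimension at least four has birational automorphisms whose blow-up centers do not cancel in any weak factorization. For a cubic fourfold, the cancellation provided by the theory of atoms therefore holds for the Hodge structures of the centers, but fails for the centers themselves. We deduce that the group of birational automorphisms of any such cubic surjects onto a free abelian group whose rank is the continuum. In particular, it is not generated by involutions, nor by regularizable elements. This extends a theorem of Lin and Shinder from projective spaces to all smooth cubics, including the irrational ones.
\end{abstract}

\maketitle

\section{Introduction}

Recent results on the birational geometry of fourfolds of K3 type come from keeping track of the centers in a weak factorization. Hodge atoms \cite{kkpy} attach an invariant to each center, and these invariants cancel along a birational automorphism. This is how the very general cubic fourfold was proved to be irrational in \cite{kkpy}, and not to be birational to a Verra fourfold in \cite{bgmp}. The cancellation was then refined to the integral transcendental lattices of the surface centers \cite{openai, guere}, which gave the irrationality of the very general Verra fourfold \cite{guere}.

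One may ask whether the centers themselves cancel, up to birational equivalence. They do not for $\PP^4$, by \cite{hl, ls}, but these examples take place on rational varieties. An irrational cubic could be expected to behave differently. Its classical birational automorphisms are involutions, given by the third intersection point with a line or by a conic bundle structure, and centers always cancel along a product of involutions. In dimension two, Manin proved that the birational automorphism group of a cubic surface of Picard number one over a perfect field is generated by involutions and projective automorphisms \cite{manin}.

\medskip
We show that the picture is different for every smooth cubic of dimension at least four. We fiber the cubic into cubic threefolds, and prove that the generic fiber has a Pfaffian equation over the function field of the base. It then has many birational maps to a Fano threefold of degree $14$. Each of them blows up an elliptic quintic and contracts a divisor onto another one. The main point is to choose these curves so that their total spaces are not birational over $\CC$.

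Recall that a birational automorphism is \emph{pseudo-regularizable} if it is an isomorphism in codimension one on some normal projective model.

\begin{theorem}\label{main}
Let $X$ be a smooth complex cubic hypersurface of dimension $n\geq 4$.
\begin{enumerate}
\item There exist $f\in\Bir(X)$ and a non-uniruled variety $Z$ of dimension $n-2$ such that, in every weak factorization of $f$, more blow-ups than blow-downs have a center birational to $Z$.
\item More precisely, counting centers defines a surjective homomorphism
$$\Bir(X)\longrightarrow \bigoplus_{I}\ZZ,$$
where $I$ has the cardinality of $\CC$. Its kernel contains all the elements of finite order and all the pseudo-regularizable elements. In particular $\Bir(X)$ is not generated by involutions and automorphisms.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem applies to any Verra or Gushel--Mukai fourfold that is birational to a smooth cubic. We were not able to treat the very general Verra or Gushel--Mukai fourfold. Nor do we settle the main question left open by the works above, which is whether the very general cubic, Gushel--Mukai or Verra fourfold is stably irrational.
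\end{remark}

\subsection*{Comparison to the work of Lin and Shinder}
The homomorphism we use is the motivic invariant of Lin and Shinder \cite{ls}. The idea of making it nonzero by means of elliptic quintics without rational points is also theirs. They apply it to Cremona transformations of $\PP^3$ over a non-closed field, and reach in this way projective spaces and products with $\PP^3$ (see also \cite{ls2}). The cubic fourfolds birational to such a product are exactly the rational ones. Composing their invariant with the maximal rationally connected quotient, as we do, also appears in \cite{openai}. For cubics, the closest earlier result we know of is due to Blanc, Lamy and Zimmermann \cite{blz}, who use conic bundles to construct large quotients of $\Bir(X)$. These quotients are generated by involutions.

The birational maps from a cubic threefold to a Fano threefold of degree $14$ are classical, and go back to Fano and Iskovskikh. We follow their Pfaffian description \cite{im, kuz}. The new difficulty is that the threefold is imposed on us. In $\PP^3$ one can start from any elliptic quintic, whereas here we must find one without rational points inside a given cubic over a given function field. This is done in Propositions \ref{pfaffian} and \ref{nopoint}.

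\section{Cubic hypersurfaces}

From now on $X\subset\PP^{n+1}$ is a smooth complex cubic with $n\geq 4$. We set $m=n-3$ and $k=\CC(\PP^m)=\CC(t_1,\dots,t_m)$.

\subsection{Counting the centers}
Let $\cN$ be the set of birational classes of non-uniruled complex varieties of dimension $n-2$. For a complex variety $D$ of dimension $n-1$, let $\langle D\rangle\in\ZZ[\cN]$ be the class of its maximal rationally connected quotient if this quotient has dimension $n-2$, and zero otherwise. This only depends on the field $\CC(D)$.

Let $f\colon M\dra M'$ be a birational map between normal projective complex varieties of dimension $n$. We identify their function fields by $f$. The prime divisors of $M$ and $M'$ then define two sets of valuations $\mathcal{D}$ and $\mathcal{D}'$, which differ by finitely many elements. Following \cite{ls}, we let
$$c(f)=\sum_{D\in \mathcal{D}'\setminus\mathcal{D}}\langle D\rangle-\sum_{D\in \mathcal{D}\setminus\mathcal{D}'}\langle D\rangle\in\ZZ[\cN].$$
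This is the sum of the $\langle D\rangle$ weighted by the difference of two indicator functions, so $c(g\circ f)=c(g)+c(f)$.

The exceptional divisor of a smooth blow-up is a projective bundle over the center. Hence, in any weak factorization of $f$, the element $c(f)$ is the signed sum of the non-uniruled centers of dimension $n-2$. The homomorphism $c\colon\Bir(X)\to\ZZ[\cN]$ does not depend on the model of $X$, so it vanishes on pseudo-regularizable elements. It vanishes on elements of finite order because $\ZZ[\cN]$ has no torsion.

The same formula defines an additive invariant $c_k(f)\in\ZZ[\cN]$ for birational maps between smooth projective threefolds over $k$. Here we consider the function field of a divisor as an extension of $\CC$.

\subsection{A fibration in cubic threefolds}
Let $\ell\subset X$ be a line, with equations $x_1=\dots=x_n=0$ and coordinates $y_0,y_1$. Modulo the square of the ideal of $\ell$, the equation of $X$ is $\sum x_iq_i(y_0,y_1)$, for some binary quadrics $q_i$. We choose $\ell$ general. It is then of the first type \cite{cg}, which means that the $q_i$ span $H^0(\ell,\cO(2))$.

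Let $\Lambda$ be a general $\PP^3$ containing $\ell$. The cubic surface $S=X\cap\Lambda$ is smooth away from $\ell$ by Bertini's theorem. It is smooth along $\ell$ because two general binary quadrics have no common zero. Projecting from $\Lambda$ gives a flat morphism
$$\pi\colon \mathrm{Bl}_SX\longrightarrow\PP^m,$$
whose fibers are the sections of $X$ by the $\PP^4$'s containing $\Lambda$. Its generic fiber is a smooth cubic threefold $Y\subset\PP^4_k$. The group $\Bir(Y)$ of its birational automorphisms over $k$ is a subgroup of $\Bir(X)$.

\begin{lemma}\label{vertical}
For $f\in\Bir(Y)$, we have $c(f)=c_k(f)$.
\end{lemma}

\begin{proof}
Every fiber of $\pi$ has $S$ as a hyperplane section. So it is an integral cubic threefold which is smooth, or has a double point, or is a cone over $S$. In all cases it is unirational. A prime divisor $D$ of $\mathrm{Bl}_SX$ that does not dominate $\PP^m$ is therefore fibered in unirational varieties over a hypersurface of $\PP^m$. Its rationally connected quotient has dimension at most $n-4$, so $\langle D\rangle=0$. The other prime divisors are those of $Y$. Their valuations are the ones that are trivial on $k$, and $f$ preserves this condition.
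\end{proof}

\subsection{A Pfaffian equation}
A smooth complex cubic threefold is Pfaffian \cite{beauville}. We need such an equation over $k$, and the surface $S$ provides one.

\begin{lemma}\label{cycle}
The threefold $Y$ contains a curve $C_0$ of degree five, defined over $k$ and spanning $\PP^4_k$, which is geometrically the union of two smooth rational curves meeting transversely at two points.
\end{lemma}

\begin{proof}
Write $S$ as the blow-up of $\PP^2$ at six points, in such a way that $\ell$ is the strict transform of the conic through five of them. The lines of $\PP^2$ give a net of twisted cubics on $S$, which restricts isomorphically to $|\cO_\ell(2)|$.

The generic $\PP^4$ containing $\Lambda$ is obtained by adding a generic direction to $\Lambda$, so $\ell$ is still of the first type in $Y$. In other words, if $\Pi\subset\PP^4_k$ is a plane containing $\ell$ and $Y\cap\Pi=\ell\cup Q$, the map $\Pi\mapsto Q\cap\ell$ is an isomorphism onto $|\cO_\ell(2)|$.

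Choose $\Pi$ general and defined over $k$. Then $Q$ is a smooth conic, which meets the hyperplane $\Lambda$ transversely along $z=Q\cap\ell$. The unique twisted cubic $\Gamma$ of the net containing $z$ is smooth and defined over $k$. We take $C_0=\Gamma\cup Q$.
\end{proof}

\begin{prop}\label{pfaffian}
Write $\PP^4_k=\PP(A)$ and $W=k^6$. There is a $k$-linear map $A\to\wedge^2W^\vee$, $a\mapsto\omega_a$, such that $Y$ is defined by $\mathrm{Pf}(\omega_a)=0$ and $\omega_a$ has rank four at every point of $Y$. If $K\subset W\otimes\cO_Y$ is the kernel bundle, then $E=K^\vee$ has determinant $\cO_Y(2)$, and $C_0$ is the zero locus of a section $s_0\in W^\vee=H^0(Y,E)$.
\end{prop}

\begin{proof}
The curve $C_0$ is geometrically reduced and connected, with trivial dualizing sheaf. Thus $h^0(\cO_{C_0}(1))=5$, and $H^1(\mathcal{I}_{C_0}(i))=0$ for $i\leq 1$. A general hyperplane section consists of five points spanning $\PP^3$. No four of them are collinear, so they impose independent conditions on forms of degree at least two. By induction, $H^1(\mathcal{I}_{C_0}(i))=0$ for all $i$.

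Since $\omega_Y=\cO_Y(-2)$, the Serre construction gives a rank two bundle $E$ over $k$, with an exact sequence
$$0\longrightarrow\cO_Y\longrightarrow E\longrightarrow \mathcal{I}_{C_0/Y}(2)\longrightarrow 0.$$
We get $H^1(E(i))=0$ for all $i$, and $H^0(E(-1))=0$. As $E^\vee=E(-2)$, Serre duality gives $H^2(E(i))=0$ for all $i$, and $H^3(E(-3))=0$. So $E(-1)$, $E(-2)$ and $E(-3)$ have no cohomology, and the minimal resolution of $E$ on $\PP^4_k$ is linear:
$$0\longrightarrow\cO(-1)^6\longrightarrow\cO^6\longrightarrow E\longrightarrow 0.$$
By \cite[Theorem B and Corollary 2.4]{beauville}, over a field of characteristic different from two, a rank two bundle on an integral hypersurface with no intermediate cohomology and with determinant a power of $\cO(1)$ has a skew-symmetric minimal resolution, whose Pfaffian defines the hypersurface. Our matrix has corank two along $Y$ because $E$ is locally free of rank two, and its cokernel is dual to its kernel.
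\end{proof}

\section{Elliptic quintics}

\subsection{Birational maps to a Fano threefold of degree fourteen}
Let $V\subset G(2,W)$ be the variety of planes that are isotropic for all the forms $\omega_a$. It is a linear section of the Grassmannian. We denote by $U$ the tautological bundle on $V$.

\begin{lemma}\label{V}
The variety $V$ is a smooth threefold of degree $14$, with $\omega_V=\det U$. Over $\overline{k}$, it contains no plane, and its lines form a family of dimension at most one.
\end{lemma}

\begin{proof}
We work over $\overline{k}$. The differential of the equation $\omega_a$ vanishes at $P\in V$ only if $P\subset\ker\omega_a$. For $a\neq 0$ this forces $a\in Y$ and $K_a=P$. But the tangent hyperplane at $\omega_a$ to the Pfaffian hypersurface consists of the forms vanishing on $K_a$. It would contain the image of $A$, and $Y$ would be singular at $a$. So $V$ is a smooth threefold, and its canonical bundle is given by adjunction.

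By the Lefschetz theorem, every surface in $V$ has degree divisible by $14$, so there is no plane. Lines have anticanonical degree one, hence they do not cover $V$. A two-dimensional family of lines would therefore sweep out a surface, and this surface would be a plane.
\end{proof}

A linear form $s\in W^\vee$ defines sections of the globally generated bundles $E=K^\vee$ and $U^\vee$. Their zero loci are
$$C_s=\{a\in Y \mid K_a\subset\ker s\},\qquad C'_s=\{P\in V\mid P\subset\ker s\}.$$
For $w\in\PP(W)$, let $r(w)$ be the dimension of the kernel of the map $A\to W^\vee$, $a\mapsto\omega_a(w,\cdot)$. The annihilator $N_w\subset W$ of its image contains $w$ and has dimension $r(w)+1$. Consider the projections
$$\PP_Y(K)\longrightarrow\PP(W)\longleftarrow\PP_V(U).$$
Their fibers over $w$ are the projectivized kernel and $\PP(N_w/w)$, respectively. Both have dimension $r(w)-1$, and the second one is a linear subspace of $V$. A line in $G(2,W)$ determines the point $w$ common to its planes. Lemma \ref{V} then shows that $r\leq 2$ everywhere, and that the locus $R=\{r=2\}$ has dimension at most one.

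We say that $s$ is \emph{good} if $C_s$ and $C'_s$ are smooth curves and the hyperplane $\{s=0\}$ meets $R$ in a finite set. This is a nonempty open condition.

\begin{prop}\label{link}
A good $s\in W^\vee$ defines a birational map $\varphi_s\colon Y\dra V$ over $k$, with
$$c_k(\varphi_s)=\langle C_s\times\PP^1\rangle-\langle C'_s\times\PP^1\rangle.$$
\end{prop}

\begin{proof}
The preimages of the hyperplane $\{s=0\}$ in $\PP_Y(K)$ and $\PP_V(U)$ are the blow-ups $\mathrm{Bl}_{C_s}Y$ and $\mathrm{Bl}_{C'_s}V$. Over the locus $r=1$, the map $(a,w)\mapsto(N_w,w)$ is an isomorphism between them. The complement of this locus is a finite union of curves on both sides. So $\varphi_s$ is a blow-up, followed by an isomorphism in codimension one and a blow-down.
\end{proof}

Let $W_5=\ker s$. The curve $C'_s$ is the section of $G(2,W_5)$ by the five hyperplanes coming from $A$. The curve $C_s$ is the locus in $\PP(A)$ where the restriction of $\omega_a$ to $W_5$ has rank two, so it is the orthogonal linear section of $G(2,W_5^\vee)$. For $s$ good, these are two curves of genus one and degree five, called dual elliptic quintics. By a theorem of Shinder and Zhang \cite[Section 2]{sz}, dual elliptic quintics over a field of characteristic zero satisfy
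\begin{equation}\label{dual}
C'_s\simeq\Pic^2(C_s).
\end{equation}
In particular they have the same $j$-invariant, which we denote by $j_s\in k$.

\begin{lemma}\label{noniso}
If $s$ is good, $j_s\neq 0,1728$ and $C_s(k)=\emptyset$, then $C_s$ and $C'_s$ are not isomorphic over $k$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $C_s$, and $\eta\in H^1(k,J)$ the class of $C_s$. It is nonzero and killed by five. By \eqref{dual}, the class of $C'_s$ is $2\eta$. The only automorphisms of $J$ are $\pm1$, so an isomorphism would give $2\eta=\pm\eta$, which is impossible.
\end{proof}

\subsection{Pencils of elliptic quintics}
We now spread everything out over a dense open subset $T\subset\CC^m$. We may assume that for every $t\in T$, the cubic $Y_t$ is smooth, the forms $\omega_a$ have rank four along it, and the zero locus of $s_0(t)$ is a curve as in Lemma \ref{cycle}. The previous subsection then applies to each $Y_t$. The good pairs $(t,s)$ form an open subset $\cU\subset T\times\CC^6$, whose fibers $\cU_t$ are all nonempty. The $j$-invariant is a regular function $j(t,s)$ on $\cU$.

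\begin{lemma}\label{nonconstant}
For every $t\in T$, the function $j(t,\cdot)$ is not constant on $\cU_t$.
\end{lemma}

\begin{proof}
Near $s_0(t)$, the zero loci have the expected dimension, so they form a flat family. Its central fiber is a cycle of two rational curves, hence $j$ tends to infinity.
\end{proof}

Fix $t\in T$, and let $\cC\subset Y_t\times\PP^5$ be the zero locus of the tautological section of $E\boxtimes\cO(1)$. We denote by $p\colon\cC\to\PP^5$ the projection.

\begin{lemma}\label{pencil}
The morphism $p$ has no section over a very general line of $\PP^5$.
\end{lemma}

\begin{proof}
The variety $\cC$ is a $\PP^3$-bundle over $Y_t$. So it is smooth, and its Picard group is generated by the two hyperplane classes. Consequently every divisor of $\cC$ has degree divisible by five over $\PP^5$.

For a general line $L$, the surface $\cC_L=p^{-1}(L)$ is smooth. It is the zero locus in $Y_t\times L$ of a section of a bundle with determinant $\cO(2,2)$, so its canonical bundle is trivial. Any section of $\cC_L\to L$ therefore has normal bundle $\cO(-2)$. Along such a section $p$ is smooth, and this normal bundle is the restriction of $\ker dp$.

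Suppose that the lemma is false. Sections are parametrized by countably many varieties, so one of them dominates the Grassmannian of lines. We get an irreducible variety $G$, \'etale over this Grassmannian, with universal line $\cL\to G$ and evaluation $\ev\colon\cL\to\PP^5$, and a morphism $\Phi\colon\cL\to\cC$ such that $p\circ\Phi=\ev$. On a general fiber $L$ of $\cL\to G$, we have
$$(\ker d\,\ev)_{|L}=\ker\big(H^0(L,N_{L/\PP^5})\otimes\cO_L\to N_{L/\PP^5}\big)\simeq\cO_L(-1)^4.$$
The differential of $\Phi$ sends this bundle to $\Phi^*(\ker dp)_{|L}\simeq\cO_L(-2)$, and any such map is zero. Thus $\Phi$ has generic rank five, and the closure of its image is a prime divisor $D\subset\cC$.

Restrict to an open subset of $\PP^5$ over which $D$ is finite and \'etale. By Bertini's theorem, the preimage in $D$ of a general line is irreducible. Since it contains a section, $D$ has degree one over $\PP^5$. This is a contradiction.
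\end{proof}

\subsection{Elliptic quintics without rational points}
For $d\geq 1$, let $P_d\subset W^\vee=k^6$ be the complex vector space of $6$-tuples of polynomials of degree at most $d$ in $t_1,\dots,t_m$. An element $s\in P_d$ is good exactly when $(t,s(t))\in\cU$ for a general $t$. Good elements form a dense open subset $P_d^\circ$, on which $j_s$ is the rational function $t\mapsto j(t,s(t))$.

\begin{prop}\label{nopoint}
For a very general $s\in P_d$, the curve $C_s$ has no point over $k$.
\end{prop}

\begin{proof}
By bounding the degrees of the coordinates of a point, we see that the $s$ with $C_s(k)\neq\emptyset$ form a countable union of constructible sets. Suppose that one of them is dense. Then $C_s$ has a point over $\KK(t_1,\dots,t_m)$ whenever $\KK\supset\CC$ is an algebraically closed field and the coefficients of $s\in P_d\otimes\KK$ are algebraically independent over $\CC$.

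Take for $\KK$ the field of Puiseux series in $\epsilon$. Fix $t^0\in T$, and choose $s',s''\in\CC^6$ spanning a line as in Lemma \ref{pencil}, for the cubic $Y_{t^0}$. Introduce new variables $u$ by $t=t^0+\epsilon u$, and let
$$s=s'+u_1s''+\epsilon\,\xi(u).$$
Here $\xi$ is a $6$-tuple of polynomials of degree $d$, whose coefficients belong to $\CC[[\epsilon]]$ and are algebraically independent over $\CC(\epsilon)$. The coefficients of $s$ in the variables $t$ are obtained from those of $\xi$ by an invertible affine transformation over $\CC(\epsilon)$. So they are algebraically independent, and $C_s$ has a point over $\KK(t)=\KK(u)$.

Consider the Gauss valuation of $\KK(u)$, whose residue field is $\CC(u)$. The pair $(t,s)$ is a point of $T\times\CC^6$ with values in the valuation ring, and it reduces to $(t^0,s'+u_1s'')$. By properness, the curve $C_{s'+u_1s''}\subset Y_{t^0}$ has a point over $\CC(u_1,\dots,u_m)$. Specializing $u_2,\dots,u_m$, it has a point over $\CC(u_1)$. This contradicts Lemma \ref{pencil}.
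\end{proof}

\section{The centers as complex varieties}

We have produced curves $C_s$ and $C'_s$ that are not isomorphic over $k$. The invariant $c$ only remembers their total spaces over $\CC$, so we must recover the field $k$ from them. For $s\in P_d^\circ$, let $Z_s\to\PP^m$ and $Z'_s\to\PP^m$ be smooth projective complex varieties with generic fibers $C_s$ and $C'_s$. They have dimension $n-2$.

\subsection{Canonical systems}

\begin{prop}\label{canonical}
For $d$ large enough, there is a dense open subset $\Omega\subset P_d^\circ$ with the following properties.
\begin{enumerate}
\item For $s\in\Omega$, the varieties $Z_s$ and $Z'_s$ are not uniruled.
\item Any birational map between two of the varieties $Z_s$, $Z'_s$, as $s$ ranges over $\Omega$, lies over a projective automorphism of $\PP^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(M,F)$ be either $(Y,E)$ or $(V,U^\vee)$. In both cases $F$ is a rank two quotient of $\cO_M^6$, and $\omega_M\otimes\det F$ is trivial. By resolving the rational map to $G(2,6)$, we can choose a smooth projective model $\rho\colon\cM\to\PP^m$ of $M$ on which $F$ extends to a quotient bundle $\cF$ of $\cO_\cM^6$. Then $\omega_\cM\otimes\det\cF\simeq\cO_\cM(D)$, where no component of $D$ dominates $\PP^m$. Hence there is an effective divisor $B\subset\PP^m$ such that
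$$-\rho^*B\leq D\leq\rho^*B.$$
We use the same $B$ in both cases. Its degree $e$ does not depend on $d$, and we assume that $2d>3e$.

Let $H$ be the hyperplane at infinity. The space $P_d$ generates the bundle $\cF(d\rho^*H)$, so the zero locus of a general $s$ is smooth of codimension two. This defines $\Omega$. Let $Z$ be the component of this zero locus that dominates $\PP^m$. It is birational to $Z_s$ or to $Z'_s$ over $\PP^m$, and by adjunction $K_Z=(D+2d\rho^*H)_{|Z}$. Since its generic fiber is geometrically connected, $\rho_*\cO_Z=\cO_{\PP^m}$. So we have inclusions of spaces of rational functions
\begin{equation}\label{sandwich}
H^0(\PP^m,2dH-B)\subset H^0(Z,K_Z)\subset H^0(\PP^m,2dH+B).
\end{equation}
In particular $Z$ has nonzero canonical forms, which proves (1). Moreover the ratios of these forms generate the subfield $k$ of $\CC(Z)$.

A birational map between two such varieties identifies their canonical forms. It therefore lies over a Cremona transformation $\gamma$ of $\PP^m$, given by coprime forms of some degree $\delta$. Pulling back by $\gamma$ all the forms of degree $2d-e$ gives a linear system of degree $\delta(2d-e)$ without fixed component. By \eqref{sandwich}, it is the moving part of a linear system of degree $2d+e$. Thus
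$$\delta\leq\frac{2d+e}{2d-e}<2,$$
and $\gamma$ is linear.
\end{proof}

\subsection{Symmetries of the $j$-invariant}
Let $N=(m+1)^2=\dim\PGL_{m+1}+1$. From now on we fix $d\geq 2N$ such that Proposition \ref{canonical} holds.

\begin{lemma}\label{symmetries}
The following subsets of $P_d^\circ$ are not Zariski dense:
\begin{enumerate}
\item the set of $s$ such that $j_s\circ\gamma=j_s$ for some $\gamma\neq1$ in $\PGL_{m+1}(\CC)$;
\item for any given $g\in k$, the set of $s$ such that $j_s=g\circ\gamma$ for some $\gamma\in\PGL_{m+1}(\CC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the pairs $(s,\gamma)$ form a constructible set. So it suffices to show that, for each fixed $\gamma$, the condition on $s$ has codimension at least $N$ near every point $\sigma\in P_d^\circ$.

Let $x_1,\dots,x_q\in T$ be distinct points, with $q\leq 2N$ and $(x_i,\sigma(x_i))\in\cU$. Since $d\geq 2N$, evaluation at these points is a linear surjection $P_d\to(\CC^6)^q$. By Lemma \ref{nonconstant}, the map
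$$s\longmapsto\big(j_s(x_1),\dots,j_s(x_q)\big)\in\CC^q$$
is therefore flat in a neighborhood of $\sigma$.

For (2), take $N$ general points. The condition prescribes the $N$ values $j_s(x_i)$, so it has codimension at least $N$. For (1), take $N$ general points together with their images by $\gamma$. These $2N$ points are distinct because $\gamma\neq 1$, and the equations $j_s(x_i)=j_s(\gamma x_i)$ define a linear subspace of codimension $N$ in $\CC^{2N}$.
\end{proof}

Let $\Omega'\subset\Omega$ be the set of $s$ such that $C_s(k)=\emptyset$ and $j_s$ has trivial stabilizer in $\PGL_{m+1}(\CC)$. By Proposition \ref{nopoint} and Lemma \ref{symmetries}, its complement in $P_d$ is contained in a countable union of proper closed subsets. We say that two elements of $\Omega'$ are \emph{equivalent} if their $j$-invariants lie in the same orbit of $\PGL_{m+1}(\CC)$.

\begin{prop}\label{distinct}
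If $s,\sigma\in\Omega'$ are not equivalent, then $Z_s$, $Z'_s$, $Z_\sigma$ and $Z'_\sigma$ define four distinct elements of $\cN$.
\end{prop}

\begin{proof}
They belong to $\cN$ by Proposition \ref{canonical}. A birational map between two of them lies over some $\gamma\in\PGL_{m+1}(\CC)$, which must match the $j$-invariants of the generic fibers. So the two varieties have the same index, say $s$, and $\gamma=1$. A birational map between $Z_s$ and $Z'_s$ is then an isomorphism $C_s\simeq C'_s$ over $k$. Having trivial stabilizer, $j_s$ is not constant, so this contradicts Lemma \ref{noniso}.
\end{proof}

\subsection{Birational automorphisms}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{symmetries}, each equivalence class in $\Omega'$ is contained in a proper closed subset of $P_d$. A complex affine space is not the union of fewer than $|\CC|$ proper closed subsets, so there are $|\CC|$ classes. Choose one representative in each. Call one of them $\sigma$, and denote by $I$ the set of the others.

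For $s\in I$, consider
$$f_s=\varphi_\sigma^{-1}\circ\varphi_s\in\Bir(Y)\subset\Bir(X).$$
Lemma \ref{vertical} and Propositions \ref{link} and \ref{canonical} give
$$c(f_s)=[Z_s]-[Z'_s]-[Z_\sigma]+[Z'_\sigma].$$
By Proposition \ref{distinct}, the coefficient of $[Z_s]$ in $c(f_s)$ is one, which proves (1). It is zero in $c(f_{s'})$ for any other $s'\in I$. So if we compose $c$ with the projection onto the coordinates $[Z_s]$, $s\in I$, the elements $f_s$ are sent to a basis of $\bigoplus_I\ZZ$. We have seen that $c$ vanishes on elements of finite order and on pseudo-regularizable elements. This proves (2).
\end{proof}

\begin{coro}
Let $X$ be a smooth complex cubic hypersurface of dimension at least four. Every abelian group of cardinality at most $|\CC|$ is a quotient of $\Bir(X)$. Moreover, $X$ contains two isomorphic open subsets whose complements are not piecewise isomorphic.
\end{coro}

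\begin{proof}
The first claim follows from Theorem \ref{main}. For the second one, take dense open subsets between which $f_s$ is an isomorphism. A piecewise isomorphism between their complements would match their divisorial components birationally, and this would give $c(f_s)=0$.
\end{proof}

\begin{remark}
When $n=4$, the minimal models of $Z_s$ and $Z'_s$ are elliptic surfaces, and they are Fourier--Mukai partners by \eqref{dual} and \cite{bridgeland}. Their rational transcendental Hodge structures are thus isometric, in agreement with the cancellation in \cite{kkpy, openai, guere}. It would be interesting to know whether $c$ vanishes on the birational automorphism group of a very general Verra fourfold.
\end{remark}

\begin{thebibliography}{99}

\bibitem{beauville} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. 48 (2000), 39--64.

\bibitem{bgmp} V. Benedetti, J. Gu\'er\'e, L. Manivel, N. Perrin, \emph{Quantum cohomology and birational geometry of Verra fourfolds}, arXiv:2605.30450.

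\bibitem{blz} J. Blanc, S. Lamy, S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021), 211--318.

\bibitem{bridgeland} T. Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. 498 (1998), 115--133.

\bibitem{cg} C. H. Clemens, P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972), 281--356.

\bibitem{guere} J. Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.

\bibitem{hl} B. Hassett, K.-W. Lai, \emph{Cremona transformations and derived equivalences of K3 surfaces}, Compos. Math. 154 (2018), 1508--1533.

\bibitem{im} A. Iliev, D. Markushevich, \emph{The Abel--Jacobi map for a cubic threefold and periods of Fano threefolds of degree 14}, Doc. Math. 5 (2000), 23--47.

\bibitem{kkpy} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

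\bibitem{kuz} A. Kuznetsov, \emph{Derived categories of cubic and $V_{14}$ threefolds}, Proc. Steklov Inst. Math. 246 (2004), 171--194.

\bibitem{ls} H.-Y. Lin, E. Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. 199 (2024), 445--478.

\bibitem{ls2} H.-Y. Lin, E. Shinder, \emph{Unboundedness for motivic invariants of birational automorphisms}, preprint.

\bibitem{manin} Yu. I. Manin, \emph{Cubic forms: algebra, geometry, arithmetic}, second edition, North-Holland, 1986.

\bibitem{openai} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, September 2026.

\bibitem{sz} E. Shinder, Z. Zhang, \emph{L-equivalence for degree five elliptic curves, elliptic fibrations and K3 surfaces}, Bull. Lond. Math. Soc. 52 (2020), 395--409.

\end{thebibliography}

\end{document}
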